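\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}


\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Entropy decay in Hessian metrics]{Entropy decay in Hessian metrics and sharp bounds for optimal transportation onto log-concave measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\nabla\Phi$ be the optimal transportation of the standard Gaussian measure $\gamma$ on $\R^d$ onto a log-concave measure whose covariance matrix has norm $\sigma^2$ and whose support has diameter $D\le\infty$. We prove that the $L^p(\gamma)$-norm of $\|D^2\Phi\|$ is at most $C\min\{\sigma\sqrt{p+\log d},\sqrt{\sigma D}\}$ for $1\le p\le\infty$. Both terms have the optimal order. In particular, the map onto an isotropic convex body is $C\sqrt d$-Lipschitz, and $C\sqrt{\log 2d}$-Lipschitz on average. The proof rests on a mixing estimate for matrix-valued densities on the Hessian manifold $M=(\R^d,D^2\Phi,\gamma)$. It yields bounds in terms of the Poincar\'e constant of the target, and the recent solution of the KLS conjecture converts them to the form above. We also replace $D$ by $\sigma$ in Kolesnikov's variance estimate, and remove the assumption of geodesic convexity from his bound on the diameter of $M$.
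\end{abstract}

\maketitle

\section{Introduction}

Let $\gamma$ be the standard Gaussian measure on $\R^d$ and let $\nu=e^{-W}dx$ be a log-concave probability measure, where the convex function $W$ may take the value $+\infty$. The optimal transportation $\nabla\Phi$ of $\gamma$ onto $\nu$ solves the Monge--Amp\`ere equation
$$
(2\pi)^{-d/2}e^{-|x|^2/2}=e^{-W(\nabla\Phi)}\det D^2\Phi .
$$
We ask how large the operator norm $\Lambda=\|D^2\Phi\|$ can be, either uniformly or in $L^p(\gamma)$.

Three lengths are attached to $\nu$. We write $\sigma^2$ for the operator norm of its covariance matrix, $D\in(0,\infty]$ for the diameter of its support, and $\kappa^2$ for the best constant in the Poincar\'e inequality $\Var_\nu f\le\kappa^2\int|\nabla f|^2d\nu$. The letters $C,c$ denote positive universal constants. It is classical \cite{KLS,Bob} that
\begin{equation}\label{lengths}
\sigma^2\le\kappa^2\le C\inf_z\int|y-z|^2\,d\nu(y)\le CD^2 .
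\end{equation}
The conjecture of Kannan, Lov\'asz and Simonovits, proved in the recent preprints \cite{BKL,BK}, states that
\begin{equation}\label{kls}
\kappa\le C\sigma\qquad\text{for every log-concave }\nu .
\end{equation}
The diameter is usually much larger. The uniform measure on an isotropic convex body has $\sigma=1$, whereas $\sqrt d\le D\le 2(d+1)$, see \cite{KLS}.

Caffarelli's contraction theorem \cite{Caf} bounds $\Lambda$ when $W$ is uniformly convex. To treat convex bodies, Kolesnikov \cite{K} studied the metric-measure space $M=(\R^d,D^2\Phi,\gamma)$. He showed that its Bakry--\'Emery tensor is non-negative and deduced that
\begin{equation}\label{old}
\int\Lambda\,d\gamma-\Bigl(\int\sqrt\Lambda\,d\gamma\Bigr)^2\le CD ,
\end{equation}
leaving open whether $\int\Lambda\,d\gamma\le CD$. Klartag and Kolesnikov \cite{KK} proved that the logarithm of each eigenvalue of $D^2\Phi$ has bounded variance, which controls the fluctuations of the eigenvalues but not their size. The question was answered by Gw\'o\'zd\'z \cite{Gw}, who proved by a maximum principle that
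\begin{equation}\label{gw}
\Lip(\nabla\Phi)\le D/\sqrt{2\pi}.
\end{equation}
This is optimal among bounds that involve $D$ alone. To our knowledge, \eqref{gw} and its directional version in \cite{Gw} are the best estimates available for general convex bodies. Our main result is the following.

\begin{theorem}\label{main}
For every log-concave $\nu$, the distributional Hessian $D^2\Phi$ is locally integrable and
\begin{align}
\Bigl(\int\Lambda^p\,d\gamma\Bigr)^{1/p}&\le C\sigma\sqrt{p+\log d},\qquad 1\le p<\infty,\label{Lp}\\
\Lip(\nabla\Phi)&\le C\sqrt{\sigma D},\label{Linf}\\
\int\Lambda\,d\gamma-\Bigl(\int\sqrt\Lambda\,d\gamma\Bigr)^2&\le C\sigma.\label{var}
\end{align}
Moreover, the eigenvalues $\lambda_1,\dots,\lambda_d$ of $D^2\Phi$ satisfy
\begin{equation}\label{tail}
\frac1d\sum_{i=1}^d\gamma(\lambda_i>s)\le e^{1-cs^2/\sigma^2},\qquad s\ge0 .
\end{equation}
\end{theorem}

We prove all four inequalities with $\kappa$ in place of $\sigma$. The result \eqref{kls} is used only to pass from $\kappa$ to $\sigma$. By \eqref{lengths}, the versions with $\kappa$ already contain \eqref{old} and, apart from the numerical constant, \eqref{gw}.

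For an isotropic convex body, the right-hand sides of \eqref{old} and \eqref{gw} have order between $\sqrt d$ and $d$. Theorem \ref{main} bounds the variance of $\sqrt\Lambda$ by $C$, the mean of $\Lambda$ by $C\sqrt{\log 2d}$, and its supremum by $C\sqrt d$. Inequality \eqref{Lp} is sharp for all $p$ and $d$, as products of exponential laws show, and \eqref{Linf} is sharp for regular simplices. Averaged bounds with a polylogarithmic dependence on $d$ were known for the Brownian transport map of Mikulincer and Shenfeld \cite{MS}, which is defined on the Wiener space and is not optimal. Inequality \eqref{Linf} is a transportation counterpart of the theorem of Lee and Vempala \cite{LV} that an isotropic log-concave measure has log-Sobolev constant at most $CD$.

We derive \eqref{Linf} from a criterion which also covers unbounded supports. Let $\mathcal W_2$ be the quadratic Kantorovich distance and $H(\cdot|\cdot)$ the relative entropy, and put
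$$
\tau(q)=\tau_\nu(q)=\sup\{\mathcal W_2(\eta,\nu):\ H(\eta|\nu)\le q\}.
$$

\begin{theorem}\label{criterion}
For every log-concave $\nu$ and every integer $l\ge0$,
$$
\Lip(\nabla\Phi)\le C\Bigl(2^{l/2}\kappa+\sum_{k>l}2^{-k/2}\tau(2^k)\Bigr).
$$
\end{theorem}

\begin{corollary}\label{cor}
{\rm(a)} Let $\nu$ be the uniform measure on a convex body. If some $m$-Lipschitz map pushes $\gamma$ forward onto $\nu$, then $\Lip(\nabla\Phi)\le Cm\log 2d$.

{\rm(b)} If $\nu$ is log-concave and $\int e^{|y/R|^\alpha}d\nu\le2$ for some $\alpha>2$ and $R>0$, then $\Lip(\nabla\Phi)\le C_\alpha R$, where $C_\alpha$ depends only on $\alpha$.
\end{corollary}

Thus, for convex bodies, the optimal map has the smallest possible Lipschitz constant up to a logarithmic factor. Part (b) fails for $\alpha=2$: in Section \ref{sec-sharp} we give a log-concave Lipschitz image of $\gamma$ in the plane for which the optimal map is not Lipschitz.

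Let us describe the method. Let $P_t$ be the heat semigroup of $M$. The twice differentiated Monge--Amp\`ere equation gives $D^2\Phi\le t\,\Id+P_t(D^2\Phi)$, and the mean of $D^2\Phi$ is at most $\sigma\,\Id$. So the size of $D^2\Phi$ is governed by a mixing time of $P_t$. Since the top eigenvector varies from point to point, we need this time for matrix-valued densities $\rho$. Our main step is the inequality
$$
\int_0^\infty t\,I(P_t\rho)\,dt\le\Ent(\rho),
$$
in which $I$ is the \emph{Euclidean} Fisher information relative to the \emph{target} measure. It shows that a density of entropy $q$ mixes in time $C\kappa\sqrt q$.

The Bakry--\'Emery tensor used in this step was computed in \cite{K}. The idea that a uniformly log-concave source lets Bochner's formula control Euclidean gradients on the target appears, at the level of $L^2$-norms, in the work of Han and Zhu \cite{HZ} and of Letrouit and Manole \cite{LM}. The method of Bakry and \'Emery \cite{BE} was extended to matrix-valued functions by Li, Junge and LaRacuente \cite{LJL}; see also \cite{GJL,HT}. Our computation is of the same kind, but we do not compare the curvature with the metric of $M$, because such a comparison would require the bound on $\Lambda$ that we want to prove.

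Finally, the next theorem was proved in \cite[Theorem 1.3]{K} for geodesically convex $M$, and it was suggested there that this assumption is unnecessary. We confirm this by an elementary argument.

\begin{theorem}\label{diam}
If $\nu$ is the uniform measure on a convex body, then $\diam(M)\le Cd^{1/4}\sqrt D$.
\end{theorem}

\section{Diffusion semigroup of the Hessian metric}

We call $\nu$ \emph{regular} if $W\in C^\infty(\R^d)$ and $\varepsilon\,\Id\le D^2W\le\varepsilon^{-1}\Id$ for some $\varepsilon>0$. In Sections 2--4 the measure $\nu$ is regular. Then $\nabla\Phi$ is a smooth diffeomorphism of $\R^d$ \cite{CEF}. Caffarelli's theorem \cite{Caf}, applied to $\nabla\Phi$ and to its inverse, shows that the matrix $g=(g_{ij})=D^2\Phi$ and its inverse $(g^{ij})$ are bounded. In particular, $M$ is complete. Its weighted Laplacian is
$$
Lf=g^{ij}f_{ij}-\langle\nabla W(\nabla\Phi),\nabla f\rangle .
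$$
Here subscripts on functions denote partial derivatives, repeated upper and lower indices are summed, and $\langle\cdot,\cdot\rangle$ and $|\cdot|$ are Euclidean.

The operator $L$ is essentially self-adjoint on $C_0^\infty\subset L^2(\gamma)$. Its drift grows at most linearly, so the associated diffusion does not explode. Hence $P_t=e^{tL}$ is a symmetric Markov semigroup with $P_t1=1$. For bounded measurable $f$, the function $P_tf(x)$ is smooth on $(0,\infty)\times\R^d$. We let $P_t$ act on matrix-valued functions entrywise, and this action preserves the order of symmetric matrices.

We take two computations from \cite[Section 7.1 and Theorem 4.3]{K}. The first is
\begin{equation}\label{Lg}
Lg_{ij}=-\delta_{ij}+\bigl(g\,D^2W(\nabla\Phi)\,g\bigr)_{ij}+g^{ak}g^{bl}\Phi_{abi}\Phi_{klj},
\end{equation}
where the last two terms are non-negative matrices. The second is that the Bakry--\'Emery tensor $\mathrm R$ of $M$ satisfies
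\begin{equation}\label{Ric}
\mathrm R(\xi,\xi)\ge\tfrac12|\xi|^2,\qquad\xi\in\R^d .
\end{equation}
We write $\partial^k=g^{kl}\partial_l$. This is the derivative $\partial/\partial y_k$ in the coordinates $y=\nabla\Phi(x)$. Therefore the Poincar\'e inequality for $\nu$ reads
\begin{equation}\label{poin}
\Var_\gamma f\le\kappa^2\int\sum_k(\partial^kf)^2\,d\gamma .
\end{equation}

To integrate by parts, fix $\zeta\in C_0^\infty(\R^d)$ with $0\le\zeta\le1$ and $\zeta=1$ on the unit ball, and set $\zeta_r(x)=\zeta(x/r)$. The bounds on the coefficients of $L$ give
\begin{equation}\label{cut}
|L\zeta_r|\le C_\nu\mathbf 1_{\{|x|\ge r\}},\qquad r\ge1,
\end{equation}
with $C_\nu$ independent of $r$.

\begin{lemma}\label{sub}
One has $g\le t\,\Id+P_tg$ for all $t\ge0$, and $\int g\,d\gamma\le\kappa\,\Id$.
\end{lemma}

\begin{proof}
Let $v$ be a unit vector. The function $u=\Phi_{vv}$ is smooth and bounded, and $Lu\ge-1$ by \eqref{Lg}. If $x_t$ is the diffusion generated by $L$, then $u(x_t)+t$ is a local submartingale which is bounded on bounded time intervals. Hence $u\le t+P_tu$. Gaussian integration by parts gives
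$$
\int\Phi_{vv}\,d\gamma=\int\langle x,v\rangle\,\Phi_v\,d\gamma\le(\Var_\gamma\Phi_v)^{1/2}\le\sigma\le\kappa.\qedhere
$$
\end{proof}

\section{$\Gamma_2$-calculus for matrix-valued densities}

A \emph{density} is a bounded measurable function $\rho$ on $\R^d$, with values in the non-negative symmetric $n\times n$ matrices, such that $\int\Tr\rho\,d\gamma=1$. It is \emph{strictly positive} if $\rho\ge\delta\,\Id$ for some $\delta>0$. Set
$$
\bar\rho=\int\rho\,d\gamma,\qquad
\Ent(\rho)=\int\Tr(\rho\log\rho)\,d\gamma-\Tr(\bar\rho\log\bar\rho).
$$
The function $A\mapsto\Tr(A\log A)$ is convex. By Jensen's inequality, $\Ent(P_t\rho)$ is non-negative and non-increasing in $t$.

Let $Q_A(X)$ be the second derivative of $\Tr(A\log A)$ at $A>0$ in the direction of a symmetric matrix $X$, and let $Q_A(X,Y)$ be the associated bilinear form. In an eigenbasis of $A$, with eigenvalues $a_i$,
\begin{equation}\label{Q}
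Q_A(X)=\sum_{i,j}\frac{\log a_i-\log a_j}{a_i-a_j}\,X_{ij}^2
=\int_0^1\sum_{i,j}\frac{X_{ij}^2}{sa_i+(1-s)a_j}\,ds ,
\end{equation}
where the first quotient means $1/a_i$ if $a_i=a_j$. The last integrand is the supremum, over all real matrices $Z$, of
$$
2\Tr(Z^TX)-\Tr\bigl(Z^T(sAZ+(1-s)ZA)\bigr),
$$
which is linear in $(A,X)$. Hence the smooth function $(A,X)\mapsto Q_A(X)$ is jointly convex, a fact due to Lieb \cite{Lieb}. For a smooth strictly positive density we define
$$
I(\rho)=\int\sum_kQ_\rho(\partial^k\rho)\,d\gamma .
$$

\begin{theorem}\label{key}
Every strictly positive density $\rho$ satisfies
$$
\int_0^\infty t\,I(P_t\rho)\,dt\le\Ent(\rho).
$$
\end{theorem}

\begin{proof}
For $t>0$ write $\rho_t=P_t\rho$ and
$$
\varphi=\Tr(\rho_t\log\rho_t),\qquad h=g^{ij}Q_{\rho_t}(\partial_i\rho_t,\partial_j\rho_t)\ge0 .
$$
Since $(L-\partial_t)\rho_t=0$, the chain rule gives $(L-\partial_t)\varphi=h$.

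{\bf Step 1.} We claim that
\begin{equation}\label{bochner}
(L-\partial_t)h\ge\sum_kQ_{\rho_t}(\partial^k\rho_t).
\end{equation}
Fix a point $x_0$. Extend a $g$-orthonormal basis at $x_0$ to a local frame $\xi_1,\dots,\xi_d$ by parallel transport along the geodesics from $x_0$. The covariant derivative and the connection Laplacian of each $\xi_i$ vanish at $x_0$. Put $X_i=\xi_i^l\partial_l\rho_t$, so that $h=\sum_iQ_{\rho_t}(X_i)$ near $x_0$. The weighted Bochner--Weitzenb\"ock formula, applied to each entry of $\rho_t$, gives
$$
(L-\partial_t)X_i=\sum_j\mathrm R(\xi_i,\xi_j)X_j\qquad\text{at }x_0 .
$$
Now apply the chain rule to $Q_{\rho_t}(X_i)$ as a function of the pair $(\rho_t,X_i)$. The second-order term is non-negative by joint convexity. Thus, at $x_0$,
$$
(L-\partial_t)h\ge2\sum_{i,j}\mathrm R(\xi_i,\xi_j)\,Q_{\rho_t}(X_i,X_j)
\ge\sum_{i,j}\langle\xi_i,\xi_j\rangle\,Q_{\rho_t}(X_i,X_j).
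$$
The second inequality holds by \eqref{Ric}, since the Gram matrix $(Q_{\rho_t}(X_i,X_j))_{i,j}$ is non-negative. The last sum equals $\sum_kQ_{\rho_t}(\sum_i\xi_i^kX_i)$. As $\sum_i\xi_i^k\xi_i^l=g^{kl}$, we have $\sum_i\xi_i^kX_i=\partial^k\rho_t$, and \eqref{bochner} follows.

{\bf Step 2.} Fix $0<s<T$. For any smooth $\psi$ on $[s,T]\times\R^d$,
$$
\int_s^T\!\!\int\zeta_r\,(L-\partial_t)\psi\,d\gamma\,dt
=\int\zeta_r\bigl(\psi(s)-\psi(T)\bigr)d\gamma+\int_s^T\!\!\int\psi\,L\zeta_r\,d\gamma\,dt .
$$
If $\psi\in L^1(dt\otimes\gamma)$, the last term tends to zero as $r\to\infty$, by \eqref{cut}. First take the bounded function $\psi=\varphi$. Fatou's lemma shows that $h\in L^1(dt\otimes\gamma)$. We may therefore take $\psi=\varphi+(t-s)h$. For this function
$$
(L-\partial_t)\psi=(t-s)(L-\partial_t)h,\qquad\psi(s)=\varphi(s),\qquad\psi(T)\ge\varphi(T).
$$
By \eqref{bochner} and Fatou's lemma,
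$$
\int_s^T(t-s)\,I(\rho_t)\,dt\le\Ent(\rho_s)-\Ent(\rho_T)\le\Ent(\rho).
$$
Let $s\to0$ and $T\to\infty$.
\end{proof}

We denote by $A_+$ the positive part of a symmetric matrix, by $\|\cdot\|_1$ the trace norm, and by $\|\cdot\|_{HS}$ the Hilbert--Schmidt norm.

\begin{corollary}\label{mix}
For every density $\rho$ and every $t>0$,
$$
\int\Tr(P_t\rho-\bar\rho)_+\,d\gamma\le\frac{\kappa\sqrt{\Ent(\rho)}}{t}.
$$
\end{corollary}

\begin{proof}
Replacing $\rho$ by $(1-\delta)\rho+\delta\,\Id/n$ and letting $\delta\to0$, we may assume that $\rho$ is strictly positive. Put $\rho_t=P_t\rho$ and $S=\sqrt{\rho_t}$.

In an eigenbasis of $A$, the derivative of $\sqrt A$ in the direction $X$ has entries $X_{ij}/(\sqrt{a_i}+\sqrt{a_j})$. The Cauchy--Schwarz inequality for $\int_b^as^{-1/2}ds$ gives $4(\sqrt a-\sqrt b)^2\le(a-b)(\log a-\log b)$. By \eqref{Q}, it follows that $4\|\partial^kS\|_{HS}^2\le Q_{\rho_t}(\partial^k\rho_t)$. Applying \eqref{poin} to the entries of $S$, we get
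$$
\iint\|S(x)-S(x')\|_{HS}^2\,d\gamma(x)\,d\gamma(x')\le\tfrac12\kappa^2I(\rho_t).
$$
Also $\iint\|S(x)+S(x')\|^2_{HS}\,d\gamma\,d\gamma\le4$. The identity
$$
2(A^2-B^2)=(A-B)(A+B)+(A+B)(A-B)
$$
shows that $\|A^2-B^2\|_1\le\|A-B\|_{HS}\|A+B\|_{HS}$. Hence
$$
\omega(t):=\int\|\rho_t-\bar\rho\|_1\,d\gamma
\le\iint\|\rho_t(x)-\rho_t(x')\|_1\,d\gamma\,d\gamma\le\kappa\sqrt{2I(\rho_t)} .
$$
The function $\omega$ is non-increasing by Jensen's inequality. So Theorem \ref{key} gives $\frac12t^2\omega(t)^2\le2\kappa^2\Ent(\rho)$. Finally, $\int\Tr(\rho_t-\bar\rho)\,d\gamma=0$, and therefore the integral in the statement equals $\omega(t)/2$.
\end{proof}

\section{Applications: eigenvalues, uniform bounds, and variance}

\subsection{Distribution of the eigenvalues}

\begin{proposition}\label{eig}
Let $G(x)$ be the matrix of the quadratic form $g(x)$ restricted to a fixed $n$-dimensional subspace of $\R^d$, in a Euclidean orthonormal basis. Let $N(s)$ be the $\gamma$-average of the number of eigenvalues of $G$ greater than $s$. Then
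$$
N(s)\le n\exp\Bigl(1-\frac{s^2}{36\kappa^2}\Bigr),\qquad s\ge0 .
$$
\end{proposition}

\begin{proof}
For $q\ge0$ let $\mathcal A_q$ be the set of measurable symmetric matrix functions $\rho$ with
$$
0\le\rho\le\frac{e^q}{n}\,\Id,\qquad\int\Tr\rho\,d\gamma\le1 .
$$
Put $a(q)=\sup_{\rho\in\mathcal A_q}\int\Tr(\rho G)\,d\gamma$. The function $a$ is bounded, since $G$ is. As $G\ge0$, moving $\rho$ towards $e^q\Id/n$ does not decrease the integral. So it suffices to consider $\rho\in\mathcal A_q$ with $\int\Tr\rho\,d\gamma=1$. For such $\rho$,
$$
\Ent(\rho)\le\log(e^q/n)+\log n=q .
$$

Take $t>e\kappa\sqrt q$ and set $\rho'=e\,(P_t\rho-\bar\rho)_+$. The eigenvalues of $P_t\rho-\bar\rho$ are at most $e^q/n$, and $\int\Tr\rho'\,d\gamma\le1$ by Corollary \ref{mix}. Hence $\rho'\in\mathcal A_{q+1}$. Moreover $P_t\rho\le\bar\rho+e^{-1}\rho'$. Lemma \ref{sub} and the symmetry of $P_t$ now give
$$
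\int\Tr(\rho G)\,d\gamma\le t+\int\Tr\bigl((P_t\rho)G\bigr)\,d\gamma\le t+\kappa+e^{-1}a(q+1).
$$
Thus $a(q)\le\kappa(1+e\sqrt q)+e^{-1}a(q+1)$. We iterate this inequality and use the boundedness of $a$:
$$
a(q)\le\kappa\sum_{j\ge0}e^{-j}\bigl(1+e\sqrt{q+j}\bigr)
\le\frac{e(1+e)}{e-1}\,\kappa\sqrt{q+1}\le6\kappa\sqrt{q+1}.
$$
The second step is Jensen's inequality for the geometric weights, whose mean is $1/(e-1)<1$.

Suppose that $N(s)>0$, and let $\Pi(x)$ be the spectral projection of $G(x)$ for the interval $(s,\infty)$. Then $\Pi/N(s)\in\mathcal A_q$ with $q=\log(n/N(s))$. Hence $s\le a(q)\le6\kappa\sqrt{q+1}$, which is the assertion.
\end{proof}

\subsection{Uniform estimates}

\begin{proposition}\label{unif}
Let $0\le l\le n$ be integers, let $v$ be a unit vector, and put
$$
s_{l,n}=15\cdot2^{l/2}\kappa+3\sum_{k=l+1}^n2^{-k/2}\tau(2^k).
$$
Then $\gamma(\Phi_{vv}>s_{l,n})\le\exp(-2^n)$.
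\end{proposition}

\begin{proof}
Let $f$ be a smooth, strictly positive scalar density, and let $\eta$ be the image of $f\gamma$ under $\nabla\Phi$. Then $\Ent(f)=H(\eta|\nu)$, and $I(f)$ is the usual Fisher information of $\eta$ relative to $\nu$. Since $W$ is convex, the HWI inequality of Otto and Villani \cite{OV} states that
\begin{equation}\label{hwi}
\Ent(f)\le\mathcal W_2(\eta,\nu)\sqrt{I(f)} .
\end{equation}
Note also that $0<\tau(2^k)<\infty$, by Talagrand's inequality for the regular measure $\nu$.

Now let $f$ be any strictly positive scalar density with $\Ent(f)\le2^k$. If $\Ent(P_tf)>2^{k-1}$, then \eqref{hwi} gives $I(P_sf)\ge4^{k-1}\tau(2^k)^{-2}$ for $0<s\le t$. Theorem \ref{key} then forces $t^2\le8\cdot2^{-k}\tau(2^k)^2$. So the entropy is at most $2^{k-1}$ at time $3\cdot2^{-k/2}\tau(2^k)$. Using this for $k=n,n-1,\dots,l+1$, we obtain
\begin{equation}\label{halving}
\Ent(f)\le2^n\ \Longrightarrow\ \Ent(P_Tf)\le2^l,\qquad T=3\sum_{k=l+1}^n2^{-k/2}\tau(2^k).
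\end{equation}

Put $u=\Phi_{vv}$. Proposition \ref{eig} for the line spanned by $v$ gives
$$
\int\exp\Bigl(\frac{u^2}{72\kappa^2}\Bigr)d\gamma\le1+\int_0^\infty e^ze^{1-2z}\,dz\le e^2 .
$$
We use the entropy inequality $\int Fw\,d\gamma\le\Ent(w)+\log\int e^Fd\gamma$ with $w=P_Tf$. Together with Lemma \ref{sub}, it shows that for $f$ as in \eqref{halving}
$$
\int uf\,d\gamma\le T+\Bigl(\int u^2P_Tf\,d\gamma\Bigr)^{1/2}\le T+\kappa\sqrt{72(2^l+2)}\le s_{l,n}.
$$

Suppose that the set $A=\{u>s_{l,n}\}$ has measure greater than $\exp(-2^n)$. The density $f=(1-\delta)\mathbf 1_A/\gamma(A)+\delta$ has entropy at most $2^n$, by convexity. Letting $\delta\to0$, we find that the average of $u$ over $A$ is at most $s_{l,n}$, a contradiction.
\end{proof}

\subsection{Fluctuations of the largest eigenvalue}

The first step of the next proof is, up to a constant, the $L^2$-estimate of \cite{HZ,LM} mentioned in the introduction.

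\begin{proposition}\label{varreg}
One has $\Var_\gamma\sqrt\Lambda\le\kappa/(2\sqrt2)$.
\end{proposition}

\begin{proof}
The Riemannian gradient $\nabla_Mf$ has components $\partial^kf$. For $f\in C_0^\infty$, the integrated Bochner formula, \eqref{Ric} and \eqref{poin} give
$$
\int(Lf)^2d\gamma\ge\int\mathrm R(\nabla_Mf,\nabla_Mf)\,d\gamma\ge\frac12\int\sum_k(\partial^kf)^2d\gamma\ge\frac{\Var_\gamma f}{2\kappa^2}.
$$
Since $C_0^\infty$ is a core, the spectral gap of $-L$ is at least $1/(\sqrt2\kappa)$. By \cite[Theorem 6.1 with $f=1$]{K},
$$
\int g^{ij}\,\partial_i\sqrt\Lambda\;\partial_j\sqrt\Lambda\;d\gamma\le\frac14 .
$$
The function $\sqrt\Lambda$ is bounded and locally Lipschitz, and $M$ is complete. Hence $\sqrt\Lambda$ lies in the domain of the Dirichlet form, and the spectral gap inequality gives the result.
\end{proof}

\section{General log-concave measures}

We use a stability theorem of E.~Milman \cite[Section 5]{Mil}: if two log-concave probability measures are at total variation distance at most $1/2$, then their Poincar\'e constants agree up to a universal factor.

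\begin{lemma}\label{approx}
For every log-concave $\nu$ there are regular measures $\nu_j$, with transportation potentials $\Phi_j$, such that
\begin{enumerate}
\item $\kappa(\nu_j)\le C\kappa(\nu)$;
\item $\limsup_j\tau_{\nu_j}(q)\le\tau_\nu(q+1)$ for every $q>0$;
\item $\Phi\in W^{2,1}_{loc}$ and $D^2\Phi_j\to D^2\Phi$ almost everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y\sim\nu$ and $Z\sim\gamma$ be independent, and let $\tilde\nu_j$ be the law of $Y+Z/j$. Its potential is smooth, is convex by Pr\'ekopa's theorem, and has Hessian at most $j^2\Id$. So the probability measure $\nu_j=z_j^{-1}e^{-\delta_j|y|^2}\tilde\nu_j$ is regular for any $\delta_j>0$. Choose $\delta_j$ so small that $z_j\ge1/2$ and that $\nu_j$ is within $1/j$ of $\tilde\nu_j$, both in total variation and in $\mathcal W_2$. Then $\nu_j\to\nu$ in both distances. Milman's theorem gives (1) after finitely many terms are discarded.

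Let $H(\eta|\nu_j)\le q$. Since $\nu_j\le2\tilde\nu_j$, we have $H(\eta|\tilde\nu_j)\le q+1$. Multiply the law of $(Y,Z)$ by the density $\frac{d\eta}{d\tilde\nu_j}(Y+Z/j)$. The new law has relative entropy at most $q+1$, and so do its two marginals. Under it, $Y+Z/j$ has distribution $\eta$, and the distribution of $Y$ is within $\tau_\nu(q+1)$ of $\nu$. The mean of $|Z|^2$ is at most $C(q+1+d)$, by the entropy inequality. Hence
$$
\mathcal W_2(\eta,\nu_j)\le Cj^{-1}\sqrt{q+1+d}+\tau_\nu(q+1)+\mathcal W_2(\nu,\nu_j),
$$
which proves (2).

Put $\Lambda_j=\|D^2\Phi_j\|$. By (1) and Proposition \ref{eig}, the sequence $\Lambda_j$ is bounded in $L^2(\gamma)$. Let $L_j$ be the operator $L$ for $\nu_j$, and let $|D^3\Phi_j|^2$ be the sum of the squares of all third derivatives. The trace of \eqref{Lg} gives
$$
L_j\Tr D^2\Phi_j\ge-d+\Lambda_j^{-2}|D^3\Phi_j|^2 .
$$
Integrate against $\zeta_r$ and let $r\to\infty$. Since $D^2\Phi_j$ is bounded, \eqref{cut} yields $\int\Lambda_j^{-2}|D^3\Phi_j|^2d\gamma\le d$. By the Cauchy--Schwarz inequality, $D^3\Phi_j$ is bounded in $L^1(\gamma)$. The integrals $\int|\nabla\Phi_j|^2d\gamma=\int|y|^2d\nu_j$ are bounded too.

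With the normalization $\int\Phi_j\,d\gamma=0$, the sequence $\Phi_j$ is therefore bounded in $W^{3,1}_{loc}$. By Rellich's theorem, a subsequence converges in $W^{2,1}_{loc}$, and almost everywhere together with its first and second derivatives. The limit is convex, and its gradient pushes $\gamma$ forward onto $\nu$. Such a gradient is unique \cite{McC}, so the limit is $\Phi$ up to a constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Assume that the series converges. With $C$ as in Lemma \ref{approx}, take
$$
s>15C\,2^{l/2}\kappa+3\sum_{k>l}2^{-k/2}\tau(2^{k+1}).
$$
Fix $n\ge l$ and a unit vector $v$. For all large $j$, the number $s$ exceeds the quantity $s_{l,n}$ associated with $\nu_j$. Proposition \ref{unif} and Fatou's lemma give $\gamma(\Phi_{vv}>s)\le\exp(-2^n)$. Let $n\to\infty$, and let $v$ run through a countable dense set. We get $0\le D^2\Phi\le s\,\Id$ almost everywhere. Since $\Phi\in W^{2,1}_{loc}$, the map $\nabla\Phi$ is $s$-Lipschitz.
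\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{eig} with $n=d$ to $\nu_j$. Lemma \ref{approx} and Fatou's lemma give \eqref{tail} with $\kappa$ in place of $\sigma$. In particular,
$$
\gamma(\Lambda>s)\le\min\{1,\ d\,e^{1-cs^2/\kappa^2}\}.
$$
Integrating in $s$, we get $\|\Lambda\|_{L^p(\gamma)}\le C\kappa\sqrt{p+\log d}$.

The left-hand side of \eqref{var} equals $\frac12\iint(\sqrt{\Lambda(x)}-\sqrt{\Lambda(x')})^2d\gamma\,d\gamma$. It is at most $C\kappa$ by Proposition \ref{varreg} and Fatou's lemma.

If $D<\infty$, then $\tau\le D$, and Theorem \ref{criterion} gives $\Lip(\nabla\Phi)\le C(2^{l/2}\kappa+2^{-l/2}D)$. By \eqref{lengths} we can choose $l\ge0$ with $2^l$ comparable to $D/\kappa$. Hence $\Lip(\nabla\Phi)\le C\sqrt{\kappa D}$. It remains to apply \eqref{kls} in all four estimates.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We use Theorem \ref{criterion} with $l=0$.

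(a) The Gaussian Poincar\'e and Talagrand inequalities pass to Lipschitz images, so $\kappa\le m$ and $\tau(q)\le m\sqrt{2q}$. Therefore
$$
\Lip(\nabla\Phi)\le C\Bigl(m+\sum_{k\ge1}\min\{m,2^{-k/2}D\}\Bigr)\le Cm\log(2+D/m).
$$
The body is the image of an isotropic one under an affine map of norm $\sigma$. Hence $D\le2(d+1)\sigma\le2(d+1)m$.

(b) If $H(\eta|\nu)\le q$, the entropy inequality gives $\int|y|^\alpha d\eta\le R^\alpha(q+1)$. So $\tau(q)\le2R(q+1)^{1/\alpha}$, and $\kappa\le CR$ by \eqref{lengths}. The series converges because $\alpha>2$.
\end{proof}

\section{Remarks on sharpness}\label{sec-sharp}

\begin{example}
Let $\nu$ be the product of $d$ copies of $e^{-y}\mathbf 1_{\{y>0\}}dy$, so that $\sigma=1$. The optimal map acts on each coordinate by $T(x)=-\log\gamma_1((x,\infty))$, where $\gamma_1$ is the standard Gaussian measure on the line. One has $T'(x)\ge x_+$, so $\Lambda\ge\max_i(x_i)_+$. Hence $\|\Lambda\|_{L^p(\gamma)}\ge c\sqrt{p+\log d}$, and \eqref{Lp} has the optimal order for all $p$ and $d$.
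\end{example}

\begin{example}
Let $\nu$ be uniform on an isotropic regular simplex, with $d\ge2$. Then $\sigma=1$ and $D$ is comparable to $d$. A barycentric coordinate $b$ satisfies $\nu(b>s)=(1-s)^d$ for $0\le s\le1$. Its mean is at most $1/3$, and by isotropy $|\nabla b|^2=\Var_\nu b\le d^{-2}$. If an $m$-Lipschitz map pushes $\gamma$ forward onto $\nu$, Gaussian concentration gives
$$
2^{-d}=\nu(b>1/2)\le\exp\Bigl(-\frac{d^2}{72m^2}\Bigr).
$$
Thus $m\ge c\sqrt d$, and no map, optimal or not, improves the order of \eqref{Linf}.
\end{example}

Finally, consider the log-concave measure
$$
\nu_0=\tfrac18\exp\bigl(-\tfrac12\|y\|_\infty^2\bigr)\,dy\quad\text{on }\R^2,\qquad\|y\|_\infty=\max\{|y_1|,|y_2|\}.
$$
It is the image of $\gamma$ under a homogeneous Lipschitz map, which sends each circle $\{|x|=r\}$ at constant speed onto $\{\|y\|_\infty=r\}$. So the terms $2^{-k/2}\tau(2^k)$ are bounded. The next result shows that this is not enough in Theorem \ref{criterion}, and that Corollary \ref{cor}(b) fails for $\alpha=2$.

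\begin{proposition}
The optimal transportation of $\gamma$ onto $\nu_0$ is not Lipschitz.
\end{proposition}

\begin{proof}
Suppose that it is $m$-Lipschitz. Both densities are positive and locally Lipschitz, so the Legendre transform $\Psi$ of $\Phi$ is of class $C^2$ \cite{CEF}. It satisfies $D^2\Psi\ge\Id/m$, and it is even in each variable by uniqueness. Hence, for $r,s\ge0$,
$$
\Psi(r,s)\ge\Psi(r,0),\quad\Psi_1(r,0)\ge0,\quad\Psi_2(r,0)=0,\quad\Psi_2(r,s)\ge s/m .
$$
The Monge--Amp\`ere equation reads
$$
|\nabla\Psi(y)|^2=\|y\|_\infty^2+2\log\det D^2\Psi(y)+2\log(4/\pi).
$$
Since $\det D^2\Psi\ge m^{-2}$, it gives
\begin{equation}\label{lower}
\Psi_1(r,0)\ge r-O(1),\qquad r\to\infty .
\end{equation}

We next bound $|\nabla\Psi|$ from above by a monotonicity argument, as in \cite{CF}. Let $r=\|y\|_\infty\ge4$ and $x=\nabla\Psi(y)\ne0$, and let $B$ be the unit disc centered at $y+\sqrt r\,x/|x|$. For $y'\in B$,
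$$
(\sqrt r+1)\,|\nabla\Psi(y')|\ge\langle\nabla\Psi(y'),y'-y\rangle\ge\langle x,y'-y\rangle\ge(\sqrt r-1)\,|x| .
$$
The map $\nabla\Psi$ pushes $\nu_0$ forward onto $\gamma$, and $\gamma(|\cdot|\ge t)=e^{-t^2/2}$ in the plane. Therefore
$$
\exp\Bigl(-\frac{|x|^2}2\Bigl(\frac{\sqrt r-1}{\sqrt r+1}\Bigr)^2\Bigr)\ge\nu_0(B)\ge\frac\pi8\exp\Bigl(-\frac{(r+\sqrt r+1)^2}2\Bigr).
$$
It follows that $|\nabla\Psi(y)|\le r+O(\sqrt r)$.

In particular, $\Psi(s,s)-\Psi(s,0)\le s^2+O(s^{3/2})$. For $r\ge s\ge4$ we also get
\begin{equation}\label{upper}
\Psi_1(r,s)\le\frac{r^2+\Psi_1(r,s)^2}{2r}\le r-\frac{s^2}{2m^2r}+O(\sqrt r).
\end{equation}
Fix $K$ with $\log K>2m^2$. Subtract \eqref{lower} from \eqref{upper} and integrate over $r\in[s,Ks]$. This gives
$$
0\le\Psi(Ks,s)-\Psi(Ks,0)\le s^2\Bigl(1-\frac{\log K}{2m^2}\Bigr)+O\bigl((Ks)^{3/2}\bigr),
$$
which is false for large $s$.
\end{proof}

\section{Diameter bound without geodesic convexity}

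\begin{proof}[Proof of Theorem \ref{diam}]
Let $\Omega$ be the interior of the body. Then $\nabla\Phi:\R^d\to\Omega$ is a smooth diffeomorphism \cite{CEF}. We use the estimate \cite[Lemma 5.1]{K}
\begin{equation}\label{dist}
d_M(x,x')^2\le|x-x'|\cdot|\nabla\Phi(x)-\nabla\Phi(x')|,
\end{equation}
which follows from the Cauchy--Schwarz inequality along the segment $[x,x']$.

Fix $x\in\R^d$ and put $y=\nabla\Phi(x)$. The sets $\Omega_k=y+2^{-k}(\Omega-y)$, $k\ge0$, decrease, have diameter $2^{-k}D$, and satisfy $\nu(\Omega_k)=2^{-kd}$. For $k\ge1$, Gaussian concentration gives
$$
\gamma\bigl(|\cdot|>\sqrt d+\sqrt{2kd}\,\bigr)\le e^{-kd}<2^{-kd}.
$$
So there is a point $x_k$ with $|x_k|\le\sqrt d\,(1+\sqrt{2k})$ and $\nabla\Phi(x_k)\in\Omega_k$. Put $x_0=0$. Since $\nabla\Phi(x_k)\to y$, we have $x_k\to x$. By \eqref{dist},
$$
d_M(0,x)\le\sum_{k\ge0}d_M(x_k,x_{k+1})
\le\sum_{k\ge0}\Bigl(2\sqrt d\,\bigl(1+\sqrt{2k+2}\,\bigr)\,2^{-k}D\Bigr)^{1/2}\le Cd^{1/4}\sqrt D .
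$$
As $x$ is arbitrary, the theorem follows.
\end{proof}

\end{document}
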